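\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\sco}{\mathrm{sc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arcsinh}{arcsinh}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

\title[Phase-dependent singular spectrum]{Almost periodic Schr\"odinger operators with phase-dependent singular spectrum on Widom sets}
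\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture, attributed to Simon, that the singular spectrum of an almost periodic Schr\"odinger operator is independent of the phase. We construct a dense set of limit-periodic potentials whose spectrum is a regular Widom set, on which every operator in the hull is reflectionless. Almost every phase has purely absolutely continuous spectrum, yet at one phase the absolutely continuous, singular continuous and point spectra each fill the whole spectrum. The method also gives a limit-periodic potential whose spectral type changes with the coupling constant. These examples answer three questions of Damanik and Fillman.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

For a bounded potential $U:\Z\to\R$, define the Schr\"odinger operator
\[
 (H_Uu)(n)=u(n+1)+u(n-1)+U(n)u(n),\qquad u\in\ell^2(\Z).
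\]
Let $\mu_U$ be the average of the spectral measures of $\delta_0$ and $\delta_1$. This probability measure has maximal spectral type. The closed supports of its absolutely continuous, singular continuous and point parts are $\sigma_\ac(H_U)$, $\sigma_\sco(H_U)$ and $\sigma_\pp(H_U)$. The \emph{singular spectrum} is $\sigma_\sco\cup\sigma_\pp$.

A measure $\nu$ on a compact set $\E\subset\R$ is \emph{reflectionless} on $\E$ if its Cauchy transform $\cC_\nu(z)=\int(t-z)^{-1}d\nu(t)$ has purely imaginary boundary values Lebesgue-almost everywhere on $\E$. A Dirichlet-regular set $\E$, with Green function $G_\E$ having its pole at infinity, is a \emph{Widom set} if
\begin{equation}\label{eq:widom}
 \sum_{I}\max_I G_\E<\infty,
\end{equation}
the sum being taken over the bounded gaps of $\E$.

Fix positive integers $q_1<q_2<\cdots$, each dividing the next, and let $\Omega=\varprojlim\Z/q_j\Z$, with its Haar measure $d\omega$. For $f\in C(\Omega,\R)$ and a \emph{phase} $\omega\in\Omega$, write $H_\omega$ and $\mu_\omega$ for the operator and the measure of the potential $n\mapsto f(\omega+n)$. These potentials are limit-periodic, and every limit-periodic potential arises in this way from some $\Omega$. The spectrum $\E$ of $H_\omega$ does not depend on $\omega$.

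\begin{theorem}\label{thm:main}
For every such group $\Omega$ there is a dense set of $f\in C(\Omega,\R)$ with the following properties.
\begin{enumerate}
\item The spectrum $\E$ is a Dirichlet-regular Widom set, and the Lyapunov exponent vanishes everywhere on $\E$.
\item For every $\omega$, the measure $\mu_\omega$ is reflectionless on $\E$ and $\sigma_\ac(H_\omega)=\E$.
\item For $\omega$ in a dense $G_\delta$ set of full Haar measure,
\[
 \sigma_\sco(H_\omega)=\sigma_\pp(H_\omega)=\varnothing .
\]
\item For $\omega=0$,
\[
 \sigma_\sco(H_\omega)=\sigma_\pp(H_\omega)=\E .
\]
\end{enumerate}
\end{theorem}

The spectrum of an almost periodic operator is the same for all phases \cite{AS}, and so is the absolutely continuous spectrum, by theorems of Kotani \cite{Ko97} and Last and Simon \cite{LS}. Jitomirskaya and Simon \cite{JS} showed that point spectrum can turn into singular continuous spectrum when the phase changes. A conjecture attributed to Simon asserts that the union of these two spectra is nevertheless independent of the phase; see \cite[Section 1.1]{AJ} and \cite[Section 3]{JM}. It has been confirmed, for instance, for small analytic or sufficiently smooth quasi-periodic potentials with Diophantine frequency \cite{El,AJ,Cai}. Theorem~\ref{thm:main} disproves the conjecture: the singular spectrum takes both extreme values, $\varnothing$ and $\E$, within one family. The potential can be arbitrarily small. Our examples are limit-periodic, and we do not decide the conjecture within the class of quasi-periodic potentials.

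The starting point of this work is the theory of reflectionless measures. Such measures are absolutely continuous on homogeneous sets \cite{SY}, and even on weakly homogeneous sets \cite{PR}. Nazarov, Volberg and Yuditskii \cite{NVY} found a reflectionless measure with an atom on a Widom set. They also outlined an example with a singular continuous part, which was completed by Li \cite{Li}. These constructions prescribe a Cauchy transform and do not produce an almost periodic operator. In the other direction, Sodin and Yuditskii obtain almost periodicity from the Direct Cauchy Theorem, which also excludes singular spectrum \cite{SY,VY}. When the Direct Cauchy Theorem fails, Volberg and Yuditskii \cite{VY} proved, under additional hypotheses that include independence of the gap labels, that no reflectionless Jacobi matrix with the given spectrum is almost periodic. Theorem~\ref{thm:main} shows that the phenomenon of \cite{NVY,Li} does occur for almost periodic Schr\"odinger operators.

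The survey of Damanik and Fillman \cite[Section 10]{DF} opens its list of problems with three questions. Is the spectral type of a limit-periodic operator always pure? Can it change within the hull? Can it change with the coupling constant? The first two also appear in \cite{DG}, and Theorem~\ref{thm:main} answers them. A short variant of the construction answers the third.

\begin{theorem}\label{thm:coupling}
There is a limit-periodic potential $V=\sum_{n\ge0}t_n\mathbf 1_{p_{n+1}\Z}$ such that $H_V$ has an eigenvalue and $H_{V/10}$ has none.
\end{theorem}

\emph{Idea of the construction:} At each stage the potential is $V+w$, where $V$ is periodic and $w$ is a small, finitely supported defect. The future singular mass is stored in eigenvalues created by $w$. Repeating $w$ with a long period makes the potential periodic again and spreads each eigenvalue into a very thin band. The resulting increase of the Widom sum is controlled by a single number $Z(V,w)$ (Lemma~\ref{lem:widom}).

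The main step is to recover all the eigenvalues with a new defect whose size and whose $Z$ are both arbitrarily small. We put a tiny bump slightly before the midpoint between two copies of $w$. It moves each eigenvalue by much more than the width of its band, but only by a subexponential multiple of that width (Lemmas~\ref{lem:pin} and~\ref{lem:pincost}). We call this \emph{pinning}. It uses the sensitivity of tunnelling to remote perturbations, known from \cite{JMS,Si85}. To obtain singular continuous mass we halve atoms repeatedly along a binary tree, following \cite{NVY,Li}. Here the halving is done by resonance with a distant copy of the defect (Lemma~\ref{lem:split}). Finally, the bound on the Widom sums makes the density of states absolutely continuous, and Kotani theory gives (iii).

\section{Finite-stage operators and local operations}\label{sec:local}

We write $R_U(n,m;z)$ for the kernel of $(H_U-z)^{-1}$ and $\|U\|$ for the supremum norm of a potential. We also regard $\delta_n$ as a potential, and put $\chi=\delta_0+\delta_1$. Every eigenvalue $e$ of $H_U$ is simple. If $\psi_e$ is a real normalized eigenvector, the \emph{mass} of $e$ is
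\[
 m(e)=\mu_U(\{e\})=\tfrac12\bigl(\psi_e(0)^2+\psi_e(1)^2\bigr)>0 .
\]

We recall some Floquet theory; see \cite[Chapter 7]{Te} and \cite[Section 2]{DF}. Let $V$ have period $p$, not necessarily minimal. Let $T(z)$ be the transfer matrix taking $(u(1),u(0))$ to $(u(p+1),u(p))$, and let $D=\tr T$. The entry $T_{21}$ is a monic polynomial. The spectrum $\E_V=D^{-1}([-2,2])$ consists of $p$ bands. The critical points of $D$ are simple, and there is one in each gap, open or closed. At a closed gap $T=\pm I$. At an endpoint of a component of $\E_V$, the matrix $T$ is not diagonalizable.

The density of states $k_V$ is the equilibrium measure of $\E_V$. It gives mass $1/p$ to each band, and $D$ maps it to the law of $2\cos\varphi$, with $\varphi$ uniform on $[0,\pi]$. Define $\rho$ by $\rho+\rho^{-1}=D$ and $|\rho|\ge1$. It is analytic off $\E_V$, and the Green function of $\E_V$ is
\[
 L_V(z)=\frac1p\log|\rho(z)|=\int\log|z-x|\,dk_V(x).
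\]
The sum \eqref{eq:widom} for $\E_V$ is therefore
\[
 W(V)=\sum_{D'(c)=0}L_V(c)=\frac1p\sum_{D'(c)=0}\arccosh\frac{|D(c)|}2 .
\]
We have the bounds
\begin{equation}\label{eq:floquet}
 \|T(z)^n\|\le Cn|\rho(z)|^n\quad(n\ge1),\qquad
 |R_V(n,m;z)|\le Ce^{-L_V(z)|n-m|},
\end{equation}
the first on bounded sets and the second on compact subsets of $\C\setminus\E_V$. If $M$ takes $(u(y-p+1),u(y-p))$ to $(u(y+1),u(y))$, then
\begin{equation}\label{eq:diag}
 R_V(y,y;z)=\pm\frac{M_{21}(z)}{\sqrt{D(z)^2-4}} .
\end{equation}
Here $M_{21}=T_{21}$ for $y=0$, and $M_{21}=-T_{12}$ for $y=1$.

A \emph{configuration} is a pair $(V,w)$, with $V$ periodic and $w$ real and finitely supported. By its \emph{eigenvalues} we mean the points of $\cD(V,w)=\sigma(H_{V+w})\setminus\E_V$. They are the zeros, all simple, of the perturbation determinant
\[
 a_w(z)=\det\bigl(I+w(H_V-z)^{-1}\bigr),\qquad z\in\C\setminus\E_V,
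\]
which tends to $1$ at infinity. The number of eigenvalues in each component of $\R\setminus\E_V$ is at most the rank of $w$. The \emph{cost} of the configuration is
\begin{equation}\label{eq:cost}
 Z(V,w)=\sum_{e\in\cD(V,w)}L_V(e).
\end{equation}

We say that configurations $(V_j,w_j)$ \emph{approximate} $(V,w)$ if $V_j+w_j\to V+w$ pointwise and boundedly. The operators then converge strongly, so $\mu_{V_j+w_j}\to\mu_{V+w}$ weakly. An eigenvalue $e\in\cD(V,w)$ \emph{persists} if there are $e_j\in\cD(V_j,w_j)$ with $e_j\to e$ and $m(e_j)\to m(e)$.

\begin{lemma}\label{lem:cont}
Suppose that $V_j\to V$ with a fixed period and $w_j\to w$ with supports in a fixed finite set. Then $W(V_j)\to W(V)$, $Z(V_j,w_j)\to Z(V,w)$, and every eigenvalue of $(V,w)$ persists.
\end{lemma}

\begin{proof}
The discriminants and their critical points converge, and $L_{V_j}\to L_V$ locally uniformly on $\C$. This proves the first claim. The operators converge in norm, so each isolated simple eigenvalue moves continuously, together with its projection. The remaining points of $\cD(V_j,w_j)$ are bounded in number and approach $\E_V$, where $L_V=0$.
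\end{proof}

The next lemma describes two defects placed far apart.

\begin{lemma}\label{lem:far}
Let $u_j\to u$ be potentials supported in a fixed finite set, let $n_j\to\infty$ be integers, and put $w_j=w+u_j(\cdot-n_jp)$. Then $(V,w_j)$ approximates $(V,w)$, and
\[
 \|w_j\|\to\max(\|w\|,\|u\|),\qquad Z(V,w_j)\to Z(V,w)+Z(V,u).
\]
For $x\in\R\setminus\E_V$, the number of eigenvalues of $(V,w_j)$ tending to $x$ is the order of vanishing of $a_wa_u$ at $x$. Their total mass tends to $\mu_{V+w}(\{x\})$. In particular, every point of $\cD(V,w)\setminus\cD(V,u)$ persists.
\end{lemma}

\begin{proof}
For large $j$ the two summands of $w_j$ have disjoint supports, and the matrix defining $a_{w_j}$ splits into blocks accordingly. The off-diagonal blocks tend to zero by \eqref{eq:floquet}. Hence $a_{w_j}\to a_wa_u$ locally uniformly off $\E_V$, and Hurwitz's theorem gives the count. All other eigenvalues are bounded in number and approach $\E_V$, which gives the limit of the cost. The statement about masses follows from weak convergence, applied to a small interval around $x$.
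\end{proof}

Our first operation creates new eigenvalues at negligible cost.

\begin{lemma}\label{lem:create}
Every configuration $(V,w)$ is approximated by configurations $(V,w_j)$ such that $\|w_j\|\to\|w\|$, $Z(V,w_j)\to Z(V,w)$, all eigenvalues of $(V,w)$ persist, and the right endpoint of each component of $\E_V$ is a limit of eigenvalues of $(V,w_j)$.
\end{lemma}

\begin{proof}
Let $b$ be such an endpoint. Since $T(b)$ is not diagonal, \eqref{eq:diag} shows that $R_V(y,y;x)$ is unbounded as $x\downarrow b$ for $y=0$ or for $y=1$. This function increases on gaps, so it tends to $-\infty$.

Fix a small $\eta>0$. For all small $t>0$, the function $1+tR_V(y,y;x)$ is positive at $b+\eta$ and therefore has a zero in $(b,b+\eta)$. Thus, for every $b$, one of $(V,t\delta_0)$ and $(V,t\delta_1)$ has an eigenvalue in $(b,b+\eta)$. Take $t<\eta$ so small that both configurations have cost less than $\eta$, and that all points of $\cD(V,w)$ are at distance more than $t$ from $\E_V$. Add a distant translate of $t\delta_0$ to $w$, and then one of $t\delta_1$, using Lemma~\ref{lem:far} twice. Letting $\eta\to0$ gives the required sequence.
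\end{proof}

Call a set $\cM\subset\cD(V,w)$ \emph{generic} if $T_{21}(e)\ne0$ for all $e\in\cM$ and the sequences $\psi_e^2$, $e\in\cM$, are pairwise distinct. To the right of the support of $w$, the vector $(\psi_e(np+1),\psi_e(np))$ is an eigenvector of $T(e)$ with eigenvalue $1/\rho(e)$. If $T_{21}(e)\neq0$, its second coordinate is nonzero, and so
\begin{equation}\label{eq:tail}
 |\psi_e(np)|=c_e|\rho(e)|^{-n}\quad\text{for all large $n$, with }c_e>0 .
\end{equation}

\begin{lemma}\label{lem:generic}
Let $\cM\subset\cD(V,w)$. There are arbitrarily small $\tau$ for which the eigenvalues of $(V,w+\tau\chi)$ that continue $\cM$ form a generic set.
\end{lemma}

\begin{proof}
For small $\tau$, each branch satisfies $e'(\tau)=\sum_n\chi(n)\psi_{e(\tau)}(n)^2>0$. Hence $T_{21}(e(\tau))=0$ for only finitely many $\tau$.

For two branches $e_1\ne e_2$, the set of $\tau$ where $\psi_{e_1(\tau)}^2=\psi_{e_2(\tau)}^2$ is closed. Suppose that it contains an interval. There $e_1'=e_2'$, so $e_2=e_1+c$ with a constant $c\ne0$. The two eigenvectors also decay at the same rate, so $|\rho(e_1)|=|\rho(e_2)|$. It follows that $D(x)^2=D(x+c)^2$ on an interval, which is impossible for a nonconstant polynomial. The exceptional $\tau$ therefore form a nowhere dense set.
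\end{proof}

The second operation halves one chosen atom and preserves the others.

\begin{lemma}\label{lem:split}
Let $\cM\subset\cD(V,w)$ be generic, $e\in\cM$ and $\eta>0$. Then $(V,w)$ is approximated by configurations $(V,w_j)$ with
\[
 \|w_j\|\le\|w\|+\eta,\qquad Z(V,w_j)\le2Z(V,w)+\eta,
\]
such that all points of $\cM\setminus\{e\}$ persist and $(V,w_j)$ has two distinct eigenvalues that tend to $e$, each with mass tending to $m(e)/2$.
\end{lemma}

\begin{proof}
The sequences $\psi_g^2$, $g\in\cM$, are distinct and have sum one, so no two are proportional. A real vector space is not a finite union of proper subspaces. Hence there is a finitely supported real $v$ with
\[
 \sum_n v(n)\psi_e(n)^2=0,\qquad \sum_n v(n)\psi_g(n)^2\ne0\quad(g\in\cM\setminus\{e\}).
\]
For small $\tau>0$ put $u_s=w+\tau v+s\chi$, where $|s|\le\tau^{3/2}$. The eigenvalue of $(V,u_s)$ near $g\in\cM$ is
\[
 g(s)=g+\tau\sum_n v(n)\psi_g(n)^2+2s\,m(g)+O(\tau^2).
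\]
Let $I$ be a closed interval centered at $e$ that contains no other point of $\sigma(H_{V+w})$. Fix $\tau$ so small that the following statements hold for all $|s|\le\tau^{3/2}$:
\begin{itemize}
\item $\|u_s\|\le\|w\|+\eta$ and $Z(V,u_s)\le Z(V,w)+\eta/2$;
\item $\cD(V,u_s)$ contains no point of $\cM\setminus\{e\}$;
\item $e(s)$ is the only eigenvalue of $(V,u_s)$ in $I$, it is interior to $I$, and
$e(-\tau^{3/2})<e<e(\tau^{3/2})$.
\end{itemize}

Consider the configuration $(V,w+u_s(\cdot-jp))$. By Lemma~\ref{lem:far} and compactness in $s$, for large $j$ and every $s$ it has exactly two eigenvalues in $I$, both interior. Eigenvalues are simple, so these are distinct, say $e_j^-(s)<e_j^+(s)$. They and their masses are therefore continuous in $s$.

At $s=\tau^{3/2}$, Lemma~\ref{lem:far} gives $m(e_j^-)\to m(e)$ and $m(e_j^+)\to0$. At $s=-\tau^{3/2}$ the two limits are interchanged. Thus for large $j$ the masses are equal at some $s_j$. Pass to a subsequence with $s_j\to s_*$, and put $w_j=w+u_{s_j}(\cdot-jp)$. Then $e(s_*)=e$, since otherwise the two masses would tend to $m(e)$ and $0$. All the assertions now follow from Lemma~\ref{lem:far}.
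\end{proof}

\section{Periodization and pinning}\label{sec:period}

Fix a configuration $(V,w)$, where $V$ has period $p$ and $w$ is supported in $(-rp,rp]$. For large $N$ put $P=Np$ and
\[
 V^{[N]}=V+\sum_{j\in\Z}w(\cdot-jP).
\]
Let $D_N$, $\E_N$ and $k_N$ be the discriminant, spectrum and density of states of this $P$-periodic potential. The symbols $T,D,\rho$ still refer to $V$. We abbreviate $a=a_w$ and $Z=Z(V,w)$, and let $X$ be the finite set where $D^2=4$. Constants may depend on $(V,w)$, but not on $N$.

The restrictions of $H_V$ and $H_{V^{[N]}}$ to $\Z/P\Z$ differ by a matrix of bounded rank. Each has one eigenvalue for each of its $P$ bands, located in that band. Hence
\begin{equation}\label{eq:count}
 |k_N(I)-k_V(I)|\le C/N\quad\text{for every interval }I .
\end{equation}

Write the transfer matrix of $V+w$ across $(-rp,rp]$ as $T^rBT^r$. Then $B$ is a real polynomial matrix of determinant one. The spectral projections of $T$ are
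\[
 \Pi_\pm=\pm\frac{T-\rho^{\mp1}I}{\rho-\rho^{-1}} .
\]
The last identity in the following lemma is a sum rule of a kind familiar from finite-gap Szeg\H o theory; compare \cite{CSZ}.

\begin{lemma}\label{lem:sumrule}
We have $a=\tr(\Pi_+B)$. With $\tilde a=\tr(\Pi_-B)$,
\begin{equation}\label{eq:DN}
 D_N=\tr(T^NB)=a\rho^N+\tilde a\rho^{-N}.
\end{equation}
On $\E_V\setminus X$, the boundary values satisfy $|a|\ge1$ and $|D_N|\le2|a|$. Moreover,
\begin{equation}\label{eq:sumrule}
 Z(V,w)=\int\log|a_w(x+i0)|\,dk_V(x).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{eq:DN} clearly holds with $\tr(\Pi_+B)$ in place of $a$. The characteristic polynomials of the two restrictions to $\Z/P\Z$ are $D_N-2$ and $\rho^N+\rho^{-N}-2$. For $z\notin\E_V$, their quotient is the determinant defining $a(z)$, with $R_V(n,m;z)$ replaced by $\sum_jR_V(n,m+jP;z)$. Letting $N\to\infty$ gives $\tr(\Pi_+B)=a$.

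On $\E_V\setminus X$, the real matrix $T$ has a basis of two complex conjugate eigenvectors. In this basis $B$ has the form $\left(\begin{smallmatrix}a&\bar b\\ b&\bar a\end{smallmatrix}\right)$, with $|a|^2-|b|^2=1$. This proves both inequalities.

Near a point $x_i\in X$ in the upper half-plane, $a$ is a nonzero meromorphic function of $\sqrt{z-x_i}$. Also $|a(\bar z)|=|a(z)|$. Thus $|a(z)|\,|z-x_i|^{-\nu_i}$ has a finite positive limit at $x_i$ for some real $\nu_i$. Let $G(z,e)$ be the Green function of $\overline\C\setminus\E_V$ with pole $e$. The function
\[
 \log|a(z)|+\sum_{e\in\cD(V,w)}G(z,e)-\sum_i\nu_i\bigl(\log|z-x_i|-L_V(z)\bigr)
\]
is harmonic on $\overline\C\setminus\E_V$ and continuous up to $\E_V$. Its value at infinity is $Z$. Its integral against $k_V$ is $\int\log|a|\,dk_V$, because $L_V(x_i)=0$. These two numbers are equal.
\end{proof}

The cost controls the growth of the Widom sum under periodization.

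\begin{lemma}\label{lem:widom}
We have
\[
 \limsup_{N\to\infty}W(V^{[N]})\le W(V)+2Z+\sqrt{2Z}.
\]
\end{lemma}

\begin{proof}
A critical point $c$ of $D_N$ contributes
\[
 P^{-1}\arccosh(|D_N(c)|/2)\le P^{-1}\log|D_N(c)|
\]
to $W(V^{[N]})$. All critical points lie in a fixed bounded interval, on which \eqref{eq:floquet} and \eqref{eq:DN} give
\begin{equation}\label{eq:crude}
 |D_N|\le CN|\rho|^N .
\end{equation}
Consecutive critical points are separated by exactly one band. By \eqref{eq:count}, every interval $I$ contains $Pk_V(I)+O(1)$ of them. We divide them into three groups.

\emph{Points outside $\E_V$.} Their number is bounded, and by \eqref{eq:crude} each contributes at most $L_V(c)+o(1)$. Those approaching $\E_V$ thus contribute $o(1)$. Differentiating \eqref{eq:DN} gives
\[
 \frac{D_N'}{N\rho^N}\longrightarrow a\,\frac{\rho'}{\rho}=\frac{aD'}{\rho-\rho^{-1}}
\]
locally uniformly off $\E_V$. By Hurwitz's theorem, the other points converge to the zeros of $aD'$, with multiplicity. This group contributes at most $W(V)+Z+o(1)$.

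\emph{Points of $\E_V$ at distance less than $\eta$ from $X$.} Here $\eta>0$ is small and fixed. Near $x_i\in X$, the polynomial $D^2-4$ vanishes to order at most two, so $|a(x)|\le C|x-x_i|^{-1}$. The $k_V$-measure of the interval between $x_i$ and $x$ is at most $C|x-x_i|^{1/2}$. List the critical points on one side of $x_i$, including $x_i$ if it is critical, as $c_1,c_2,\dots$ in order of distance. Then
\[
 j\le C_1P|c_j-x_i|^{1/2}+C_1\le C_1P\sqrt\eta+C_1 .
\]
For $j\ge2C_1$ this gives $|D_N(c_j)|\le2|a(c_j)|\le C(P/j)^2$. For $j<2C_1$ the bound $|D_N(c_j)|\le C(P/j)^2$ follows from \eqref{eq:crude}. The upper limit of the contribution of this group is therefore at most
\[
 2\,\#X\int_0^{C_1\sqrt\eta}\log(Cu^{-2})\,du,
\]
which tends to zero with $\eta$.

\emph{The remaining points.} They lie in a compact subset of $\E_V\setminus X$, where $|a|$ is continuous and $|D_N|\le2|a|$. The normalized counting measures of the critical points converge weakly to $k_V$. Hence the upper limit of the contribution is at most $\int\arccosh|a|\,dk_V$. For $s\ge0$,
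\[
 \arccosh e^s=s+\log\bigl(1+\sqrt{1-e^{-2s}}\bigr)\le s+\sqrt{2s}.
\]
By \eqref{eq:sumrule} and the Cauchy--Schwarz inequality, the integral is at most $Z+\sqrt{2Z}$. Add the three bounds and let $\eta\to0$.
\end{proof}

Periodization destroys the eigenvalues of $(V,w)$. The next lemma gives a condition under which a single bump restores one of them.

\begin{lemma}\label{lem:pin}
Let $e\in\cD(V,w)$, and let $t=t_N>0$ and $y=y_N\in\Z$. Put
\[
 \beta=|\rho(e)|^{-N},\qquad s=t\,\psi_e(y)^2>0,
\]
and suppose that $t\to0$, $Ns\to0$ and $\beta/s\to0$. Then $(V^{[N]},t\delta_y)$ approximates $(V,w)$, and $e$ persists. The eigenvalues $e_N\to e$ can be chosen with $|D_N(e_N)|\to\infty$.
\end{lemma}

\begin{proof}
Pointwise convergence is clear. Let $J=(e+s/2,e+3s/2)$. Since $a$ has a simple zero at $e$ and $Ns\to0$, formula \eqref{eq:DN} gives $|D_N|\ge cs/\beta-C$ on $J$, with $c>0$. This tends to infinity. So for large $N$ the interval $J$ is disjoint from $\E_N$. The rank-one perturbation $H'=H_{V^{[N]}+t\delta_y}$ then has at most one point of spectrum in $J$, and such a point is a simple eigenvalue.

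We construct an approximate eigenvector. For $x$ near $e$, uniformly in $y$,
\[
 1+tR_{V+w}(y,y;x)=1-\frac{s}{x-e}+O(t).
\]
Hence $H_{V+w+t\delta_y}$ has an eigenvalue $e_*=e+s(1+O(t))$. Let $\phi$ be its real normalized eigenvector. We have $\|(H_{V+w}-e)\phi\|\to0$, so $\phi\to\psi_e$ in norm after a choice of sign.

Put $L=L_V(e_*)$. The identity $\phi=-(H_V-e_*)^{-1}(w+t\delta_y)\phi$ and \eqref{eq:floquet} give
\[
 |\phi(n)|\le C\exp(-L|n|)+Ct\,|\phi(y)|\exp(-L|n-y|).
\]
Taking $n=y$ and using $t\to0$, we obtain $|\phi(y)|\le C\exp(-L|y|)$. Substituting this back gives $|\phi(n)|\le C\exp(-L|n|)$ for all $n$. Since $L=L_V(e)+O(s)$ and $Ns\to0$,
\[
 \|(H'-e_*)\phi\|=\Bigl\|\sum_{j\ne0}w(\cdot-jP)\phi\Bigr\|\le C\exp(-LP)\le C\beta .
\]
For large $N$, the distance from $e_*$ to $\R\setminus J$ is at least $s/4$. By the spectral theorem,
\[
 \|\mathbf 1_{\R\setminus J}(H')\phi\|\le C\beta/s\to0 .
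\]
Thus $H'$ has exactly one eigenvalue $e_N$ in $J$, and its normalized eigenvector tends to $\psi_e$ up to sign. In particular $m(e_N)\to m(e)$.
\end{proof}

Different eigenvalues may have exponentially different values of $\beta$. Nevertheless, one bump serves all of them, at a cost tending to zero.

\begin{lemma}\label{lem:pincost}
Let $\cM\subset\cD(V,w)$ be generic, and put
\[
 n_1=\lfloor N/2-\sqrt N\rfloor,\qquad y=n_1p,\qquad t=N^{-3}.
\]
Then $(V^{[N]},t\delta_y)$ approximates $(V,w)$, every point of $\cM$ persists, and
\[
 Z(V^{[N]},t\delta_y)\to0 .
\]
\end{lemma}

\begin{proof}
For $e\in\cM$, formula \eqref{eq:tail} gives $s=c_e^2N^{-3}|\rho(e)|^{-2n_1}$. Hence $Ns\to0$ and $\beta/s\le CN^3|\rho(e)|^{-2\sqrt N}\to0$, so Lemma~\ref{lem:pin} applies.

Let $n_2=N-n_1$. The transfer matrix of $V^{[N]}$ across $(y-P,y]$ is $M=T^{n_1}BT^{n_2}$. We claim that
\begin{equation}\label{eq:M}
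 \|M(x)\|\le CN^2|\rho(x)|^{n_2-n_1}\qquad(x\in\E_N).
\end{equation}
If $|\rho(x)|\le1+1/N$, this follows from \eqref{eq:floquet}. Otherwise $\|\Pi_\pm\|\le CN$. Since $\Pi_+$ has rank one, $\Pi_+B\Pi_+=a\Pi_+$, and similarly for $\Pi_-$. Thus
\[
 M=a\rho^N\Pi_++\rho^{n_1-n_2}\Pi_+B\Pi_-+\rho^{n_2-n_1}\Pi_-B\Pi_++\tilde a\rho^{-N}\Pi_- .
\]
On $\E_N$ we have $|D_N|\le2$, so \eqref{eq:DN} gives $|a\rho^N|\le2+|\tilde a|\le CN$. This proves \eqref{eq:M}.

Apply \eqref{eq:sumrule} to the configuration $(V^{[N]},t\delta_y)$, whose determinant is $1+tR_{V^{[N]}}(y,y;z)$. By \eqref{eq:diag} and \eqref{eq:M},
\begin{align*}
 Z(V^{[N]},t\delta_y)
 &\le\int\log\Bigl(1+\frac{C|\rho|^{n_2-n_1}}{N\sqrt{4-D_N^2}}\Bigr)dk_N\\
 &\le(n_2-n_1)\int\log|\rho|\,dk_N+\frac1\pi\int_0^\pi\log\Bigl(1+\frac{C}{N\sin\varphi}\Bigr)d\varphi .
\end{align*}
The last integral tends to zero by dominated convergence. The function $\log|\rho|$ vanishes on $\E_V$ and is uniformly bounded on $\E_N$. By \eqref{eq:count}, $k_N(\R\setminus\E_V)\le C/N$. Since $n_2-n_1\le2\sqrt N+2$, the first term is $O(N^{-1/2})$.
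\end{proof}

\section{The inductive construction}\label{sec:induction}

Functions of $\omega\bmod q_j$, $j\ge1$, are dense in $C(\Omega,\R)$, and they correspond isometrically to $q_j$-periodic potentials. Fix such a potential $V_0$ and a number $\eps>0$. We will construct the potential of Theorem~\ref{thm:main} within distance $2\eps$ of $V_0$. Let $d$ be a metric for weak convergence of probability measures on $\R$.

At each generation we keep track of a finite set $\cM_n$ of \emph{marked} eigenvalues, each labelled with a \emph{type}, $\pp$ or $\sco$. Marked eigenvalues of different generations are regarded as different objects. A \emph{pocket} of an eigenvalue $e\in\cD(V,w)$ is a nondegenerate closed interval $I_e$, centered at $e$, that contains no other point of $\sigma(H_{V+w})$.

\begin{proposition}\label{prop:induction}
There are configurations $(V_n,w_n)$ with strictly increasing periods $p_n\in\{q_j\}$, sets $\cM_n\subset\cD(V_n,w_n)$ with types and pockets, and numbers $\eps_n>0$, such that the following hold for all $n\ge0$. Here $Z_n=Z(V_n,w_n)$ and $\nu_n=\mu_{V_n+w_n}$.
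\begin{enumerate}
\item We have $\|w_n\|<2^{-n}\eps$ and $2Z_n+\sqrt{2Z_n}<2^{-n}$.
\item We have $\|V_{n+1}-V_n\|<2^{-n}\eps$ and $W(V_{n+1})<W(V_n)+2^{-n}$.
\item Each $e\in\cM_n$ has $h$ children in $\cM_{n+1}$, where $h=1$ for type $\pp$ and $h=2$ for type $\sco$. Each child $e'$ has the type of $e$, and
\[
 I_{e'}\subset I_e,\qquad \Bigl|\frac{h\,m(e')}{m(e)}-1\Bigr|\le2^{-n-2}.
\]
\item The other points of $\cM_{n+1}$ are called new. They have type $\pp$ for even $n$ and type $\sco$ for odd $n$. The right endpoint of each of the $p_{n+1}$ bands of $V_{n+1}$ is within $2^{-n}$ of a new point.
\item The pockets of generation $n$ are disjoint and have total length at most $2^{-n}$.
\item We have $d(\nu_{n+1},\nu_n)\le\eps_n$ and $\eps_{n+1}\le\eps_n/2$. Every probability measure $\nu$ with $d(\nu,\nu_n)\le2\eps_n$ satisfies
\begin{equation}\label{eq:pocket}
 \tfrac12m(e)\le\nu(I_e)\le2m(e)\qquad(e\in\cM_n).
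\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The initial step:} take $w_0=0$, $\cM_0=\varnothing$ and $\eps_0=1$.

\emph{The inductive step:} suppose that generation $n$ is given, and let $\ell$ be the number of its points of type $\sco$. We perform finitely many operations. In each one, the change of the spectral measure in the metric $d$, and the errors in the positions and intended masses of the marked eigenvalues, can be made arbitrarily small. We choose them so that the total change of the measure is at most $\eps_n$, each child lies in the interior of its parent's pocket, and the mass estimate in (iii) holds.

\emph{1. Periodize and pin.} By Lemmas~\ref{lem:cont} and~\ref{lem:generic}, we may perturb $w_n$ so that the marked set is generic and the strict inequalities (i) still hold. Replace the configuration by $(V_n^{[N]},t\delta_y)$ from Lemma~\ref{lem:pincost}, with $N$ large and $p_{n+1}=Np_n\in\{q_j\}$. By Lemma~\ref{lem:widom}, the potential $V_n^{[N]}$ satisfies the inequalities required of $V_{n+1}$ in (ii). By Lemma~\ref{lem:pincost}, we can also arrange that
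\begin{equation}\label{eq:room}
 t<2^{-n-1}\eps,\qquad 2^\ell Z(V_n^{[N]},t\delta_y)<4^{-n-4}.
\end{equation}

\emph{2. Open the gaps.} As in \cite{Av}, we change the potential at one site per period. Put $V_{n+1}=V_n^{[N]}+\tau\mathbf 1_{p_{n+1}\Z}$. If $T_N$ is the transfer matrix of $V_n^{[N]}$ over one period, that of $V_{n+1}$ is $\left(\begin{smallmatrix}1&-\tau\\0&1\end{smallmatrix}\right)T_N$. A closed gap at $x$ forces $T_N(x)=\pm\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$. This leaves finitely many possibilities for $x$, and hence for $\tau$. Choose a small $\tau$ for which all gaps are open. By Lemma~\ref{lem:cont}, the marked eigenvalues persist, and the strict inequalities in (ii) and \eqref{eq:room} are preserved. The periodic part is not changed again in this generation.

\emph{3. Split.} For each of the $\ell$ points of type $\sco$ in turn, make the current marked set generic by Lemma~\ref{lem:generic}, apply Lemma~\ref{lem:split}, and mark the two resulting eigenvalues in place of that point. Up to arbitrarily small errors, each splitting at most doubles the cost and does not increase the norm of the defect. By \eqref{eq:room}, we can finish with a defect of norm less than $2^{-n-1}\eps$ and cost less than $4^{-n-4}$.

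\emph{4. Create.} Apply Lemma~\ref{lem:create}, preserving these two inequalities, and call the resulting defect $w_{n+1}$. This gives (i) for $n+1$. All gaps are open, so we obtain an eigenvalue as close as we wish to the right endpoint of every band. Mark these as new points, with the type prescribed in (iv). They differ from the children, which stay away from $\E_{V_{n+1}}$.

Finally, choose the new pockets small enough for (iii) and (v). For $e\in\cM_{n+1}$ we have $\nu_{n+1}(I_e)=m(e)>0$ and $\nu_{n+1}(\partial I_e)=0$. The map $\nu\mapsto\nu(I_e)$ is therefore weakly continuous at $\nu_{n+1}$, and a sufficiently small $\eps_{n+1}$ gives (vi).
\end{proof}

\section{The limiting measure}\label{sec:limit}

The potentials $V_n$ converge uniformly to a potential $V$ with $\|V-V_0\|\le2\eps$. The corresponding functions on $\Omega$ converge uniformly to some $f\in C(\Omega,\R)$, and $V$ is the potential of $f$ at the phase $\omega=0$. Since $\|w_n\|\to0$, the measures $\nu_n$ converge weakly to $\mu=\mu_V$. Proposition~\ref{prop:induction}(vi) gives $d(\mu,\nu_n)\le2\eps_n$. Thus $\mu$ satisfies \eqref{eq:pocket} in every generation.

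\begin{proposition}\label{prop:singular}
Let $e\in\cM_n$. If $e$ has type $\pp$, then $I_e$ contains an atom of $\mu$. If $e$ has type $\sco$, then $\mu_\sco(I_e)>0$.
\end{proposition}

\begin{proof}
For $j\ge n$, let $A_j$ be the union of the pockets of the descendants of $e$ in generation $j$. These compact sets decrease. Their intersection $K\subset I_e$ has Lebesgue measure zero, because $|A_j|\le2^{-j}$. By Proposition~\ref{prop:induction}(iii), the total mass of the descendants in any generation is at least
\[
 m(e)\prod_{i\ge0}(1-2^{-i-2})\ge m(e)/2 .
\]
Their pockets are disjoint, so \eqref{eq:pocket} gives $\mu(A_j)\ge m(e)/4$. Hence $\mu(K)\ge m(e)/4>0$.

For type $\pp$, each $A_j$ is a single interval, so $K$ is a point. For type $\sco$, each child has at most $5/8$ of the mass of its parent. By \eqref{eq:pocket}, every $x\in K$ then satisfies $\mu(\{x\})\le2(5/8)^{j-n}m(e)$ for all $j\ge n$. Thus $\mu|_K$ is a nonzero singular continuous measure.
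\end{proof}

Let $k=\int_\Omega\mu_\omega\,d\omega$ be the density of states of $f$. It has no atoms, and its support is $\E$. By the Thouless formula, the Lyapunov exponent is
\[
 L(z)=\int\log|z-x|\,dk(x)\ge0\qquad(z\in\C).
\]
See \cite{AS,Da} for these standard facts. The sampling functions converge uniformly, so $k_{V_n}\to k$ weakly and $\E_{V_n}\to\E$ in the Hausdorff metric.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iv)}]
Let $I$ be an open interval meeting $\E$. Choose a bounded open interval $I'$ that meets $\E$ and has closure in $I$. Then $\liminf k_{V_n}(I')\ge k(I')>0$, while each band of $V_n$ has mass $1/p_n\to0$. For all large $n$, the interval $I'$ therefore meets at least two bands, and so contains the right endpoint of a band. By Proposition~\ref{prop:induction}(iv) and (v), $I$ contains pockets of both types. Proposition~\ref{prop:singular} gives $\mu_\pp(I)>0$ and $\mu_\sco(I)>0$.
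\end{proof}

\section{Regularity, Widom summability and typical phases}\label{sec:widom}

In this section we use only the uniform convergence of $V_n$ and the bound
\[
 W(V_n)\le W_*:=W(V_0)+2,
\]
which follows from Proposition~\ref{prop:induction}(ii). The next proposition proves Theorem~\ref{thm:main}(i).

\begin{proposition}\label{prop:widom}
The function $L$ vanishes on $\E$. The set $\E$ is Dirichlet regular, $G_\E=L$, and the sum \eqref{eq:widom} is at most $W_*$.
\end{proposition}

\begin{proof}
Fix $c>0$ and put $O_n=\{x\in\R:L_{V_n}(x)>c\}$. This set is disjoint from $\E_{V_n}$. The function $L_{V_n}$ is concave on each component of $\R\setminus\E_{V_n}$. Hence $O_n$ consists of two half-lines and at most $W_*/c$ bounded intervals. Their finite endpoints stay in a bounded set. Pass to a subsequence along which the number of intervals is constant and these endpoints converge, and let $Y$ be the finite set of limits.

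Each component $I$ of $\R\setminus Y$ is of one of two kinds. For the first kind, every compact subinterval of $I$ eventually lies in $O_n$. Then $k(I)=0$, so $I\cap\E=\varnothing$. For the second kind, every compact subinterval $J\subset I$ is eventually disjoint from $O_n$. The function $t\mapsto\int_J\log|s-t|\,ds$ is continuous, so weak convergence gives
\[
 \int_JL(s)\,ds=\lim_n\int_JL_{V_n}(s)\,ds\le c|J| .
\]
The bound $\int_JL\le c|J|$ extends to all compact intervals $J\subset\overline I$.

Let $I$ be of the second kind, let $x\in\overline I$, and let $J\subset\overline I$ be a shrinking interval with endpoint $x$. The averages $|J|^{-1}\int_J\log|s-t|\,ds$ tend to $\log|x-t|$ for $t\ne x$. They are bounded above uniformly for $t\in\E$. By scaling, they are bounded below by $\log|x-t|-C$ with an absolute constant $C$. This minorant is $k$-integrable, since $L(x)\ge0$. Dominated convergence gives
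\[
 L(x)=\lim|J|^{-1}\int_JL(s)\,ds\le c .
\]
The set $\E$ has no isolated points, so it is covered by the closures of the components of the second kind. Since $c$ was arbitrary, $L=0$ on $\E$.

The function $L$ is nonnegative and upper semicontinuous on $\C$, so it is continuous at every point of $\E$. It is harmonic off $\E$ and has a logarithmic pole at infinity. Thus $L=G_\E$, the set $\E$ is regular, and $k$ is its equilibrium measure.

Choose one point $x_i$ in each of finitely many bounded gaps of $\E$. For large $n$ these points lie in distinct bounded gaps of $\E_{V_n}$, and $L_{V_n}(x_i)\to L(x_i)$. Hence $\sum_iL(x_i)\le W_*$, which proves the last assertion.
\end{proof}

We use three known results. The last two apply to any ergodic Schr\"odinger operator with bounded potential; here $\{x\in\R:L(x)=0\}=\E$. We write $R_\omega$ for the resolvent kernel of $H_\omega$.
\begin{enumerate}[label=\textup{(\Alph*)}]
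\item The equilibrium measure of a regular Widom set in $\R$ is absolutely continuous with respect to Lebesgue measure; see \cite[Theorem 1.2]{NVY} and \cite[Section 1.2]{VY}.
\item For almost every $\omega$ and all $n$, we have $\operatorname{Re}R_\omega(n,n;x+i0)=0$ for Lebesgue-almost every $x$ with $L(x)=0$; see \cite{Ko84,Si83}.
\item For Lebesgue-almost every $x$ with $L(x)=0$,
\[
 \frac{dk_\ac}{dx}(x)=\frac1\pi\int_\Omega\operatorname{Im}R_\omega(0,0;x+i0)\,d\omega ;
\]
see \cite{Ko97} and, for the discrete case, \cite{Da}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)} and \textup{(iii)}]
By Proposition~\ref{prop:widom} and (A), the measure $k$ is absolutely continuous. Integrating (C) over $\E$ and using translation invariance gives
\[
 \int_\Omega\mu_{\omega,\ac}(\R)\,d\omega=k(\E)=1 .
\]
Thus $\mu_\omega$ is absolutely continuous for almost every $\omega$.

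Choose $A$ with $\E\subset(-A,A)$, and put $\xi_\omega(x)=\pi^{-1}\arg\cC_{\mu_\omega}(x+i0)\in[0,1]$. The exponential Herglotz representation reads
\begin{equation}\label{eq:exp}
 \cC_{\mu_\omega}(z)=\frac1{A-z}\exp\int_{-A}^A\frac{\xi_\omega(t)}{t-z}\,dt .
\end{equation}
The left side is continuous in $\omega$ for nonreal $z$, so $\omega\mapsto\xi_\omega$ is weakly continuous in $L^2(-A,A)$. By (B), $\xi_\omega=1/2$ almost everywhere on $\E$ for a dense set of $\omega$, and hence for every $\omega$. So every $\mu_\omega$ is reflectionless. Its absolutely continuous part has density $\pi^{-1}|\cC_{\mu_\omega}(x+i0)|$ on $\E$, which is positive almost everywhere there. Since $k$ is absolutely continuous with support $\E$, every open interval that meets $\E$ meets it in positive Lebesgue measure. Hence $\sigma_\ac(H_\omega)=\E$, proving (ii).

Off $\E$ we have $\xi_\omega\in\{0,1\}$ almost everywhere. The norm of $\xi_\omega-1/2$ in $L^2(-A,A)$ is therefore independent of $\omega$, and weak continuity improves to norm continuity. By \eqref{eq:exp} and the boundedness of the Hilbert transform, $\omega\mapsto\log|\cC_{\mu_\omega}(\cdot+i0)|$ is continuous in $L^2(-A,A)$. Fatou's lemma, along almost everywhere convergent subsequences, shows that $\omega\mapsto\mu_{\omega,\ac}(\R)$ is lower semicontinuous. The set where it takes its maximal value $1$ is thus a $G_\delta$ set. It has full measure, so it is dense. This proves (iii).
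\end{proof}

Since $V_0$ and $\eps$ were arbitrary, the proof of Theorem~\ref{thm:main} is complete.

\section{Dependence on the coupling constant}\label{sec:coupling}

We now pin a single eigenvalue by exponentially small bumps at the origin. At a smaller coupling these bumps are so weak that Gordon's argument \cite{Go} excludes eigenvalues.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Put $\lambda=1/10$. We construct new configurations $(V_n,t_n\delta_0)$, of periods $p_n$, with eigenvalues $e_n$ such that
\begin{equation}\label{eq:coupling}
 m(e_n)>\tfrac12m(e_0),\qquad
 \zeta_n:=Z(\lambda V_n,\lambda t_n\delta_0)<\tfrac15\gamma_n,\quad\text{where }\gamma_n=L_{V_n}(e_n).
\end{equation}
Start with $V_0=0$, $p_0=1$, $t_0=1$ and $e_0=\sqrt5$. Then $\gamma_0=\arcsinh(1/2)$ and $\zeta_0=\arcsinh(1/20)$, so \eqref{eq:coupling} holds.

Given generation $n$, take a large $N$ and put
\[
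 p_{n+1}=P=Np_n,\qquad V_{n+1}=V_n+t_n\mathbf 1_{P\Z},\qquad t_{n+1}=N\exp(-\gamma_nP).
\]
We have $\psi_{e_n}(0)\ne0$, because $e_n\notin\E_{V_n}$. Lemma~\ref{lem:pin} applies with $y=0$ and $s=N\beta\,\psi_{e_n}(0)^2$. As $N\to\infty$, it gives an eigenvalue $e_{n+1}\to e_n$ with $m(e_{n+1})\to m(e_n)$ and $P\gamma_{n+1}\to\infty$.

Now apply \eqref{eq:DN} to $(\lambda V_n,\lambda t_n\delta_0)$. It shows that $\E_{\lambda V_{n+1}}$ lies within distance $o(1)$ of $\sigma(H_{\lambda V_n+\lambda t_n\delta_0})$, and on the latter set $L_{\lambda V_n}\le\zeta_n$. An interval of at most $2P$ sites contains at most two points of $P\Z$. By \eqref{eq:floquet}, the transfer matrices of $\lambda V_{n+1}$ across all such intervals are bounded by a number
\[
 K=\exp\bigl((2\zeta_n+o(1))P\bigr),
\]
uniformly for energies within distance $2t_{n+1}$ of $\E_{\lambda V_{n+1}}$. Since $4\zeta_n<\gamma_n$, the quantity $PK^2t_{n+1}$ is exponentially small in $P$. By \eqref{eq:diag}, \eqref{eq:sumrule} and the inequality $\log(1+u)\le\sqrt u$,
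\[
 \zeta_{n+1}\le\frac1\pi\int_0^\pi\log\Bigl(1+\frac{Kt_{n+1}}{2\sin\varphi}\Bigr)d\varphi\le C\sqrt{Kt_{n+1}}=o(1/P).
\]
Thus we can fix $N$ so that \eqref{eq:coupling} holds for $n+1$, and
\[
 t_{n+1}\le t_n/2,\qquad|e_{n+1}-e_n|\le2^{-n},\qquad PK^2t_{n+1}\le2^{-n}.
\]

Let $V=\lim V_n$ and $e=\lim e_n$. The measures $\mu_{V_n+t_n\delta_0}$ converge weakly to $\mu_V$. Hence every closed neighborhood of $e$ has $\mu_V$-measure at least $m(e_0)/2$, and $e$ is an eigenvalue of $H_V$.

Let $x\in\sigma(H_{\lambda V})$. Since $\|V-V_{n+1}\|\le2t_{n+1}$, the point $x$ is within $2t_{n+1}$ of $\E_{\lambda V_{n+1}}$. Let $M$ be the transfer matrix of $\lambda V_{n+1}$ from $0$ to $P=p_{n+1}$ at the energy $x$. Expand the transfer matrices of $\lambda V$ from $0$ to $-P$, $P$ and $2P$ in powers of $\lambda(V-V_{n+1})$. They differ from $M^{-1}$, $M$ and $M^2$ by at most
\[
 K\bigl((1+2Kt_{n+1})^{2P}-1\bigr)=O(2^{-n}).
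\]
The Cayley--Hamilton theorem gives $\max(\|M^{-1}v\|,\|Mv\|,\|M^2v\|)\ge\|v\|/2$ for every $v\in\C^2$. So no nonzero solution of $H_{\lambda V}u=xu$ tends to zero in both directions, and $x$ is not an eigenvalue.
\end{proof}

\end{document}
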